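\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Uniqueness of Water Waves around a Surface-Piercing Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a single fixed surface-piercing cylinder of arbitrary cross-section in deep water supports no trapped mode, so that uniqueness holds at every frequency in the two-dimensional linear water wave problem. The proof combines reflection through the free surface with a Rellich identity, whose terms have a sign because the depth does. By the same method, a channel with an arbitrary bottom that is flat at infinity neither traps nor totally reflects waves, and every sloshing eigenvalue of a simply connected planar container is simple.
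\end{abstract}
\maketitle

\section{Introduction}
\label{Sintro}

In 1950, John \cite{John} proved that the time-harmonic waves around a partially immersed body are uniquely determined, provided no vertical line dropped from the free surface meets the body. Whether such geometric hypotheses are needed became a central problem of linear water wave theory (see \cite{Ursell, KMV}).

In two dimensions the problem is of Steklov type. Write $z=x+iy$, where $y$ is the \emph{depth}, and let $\Hb=\{y>0\}$. If the water occupies $W\subset\Hb$ and has free surface $F\subset\R$, the potential of an unforced oscillation satisfies
\begin{equation}
\label{Ewave}
\begin{cases}
\Delta u=0 & \text{in } W,\\
\partial_n u=\nu u & \text{on } F,\\
\partial_n u=0 & \text{on } \partial W\setminus F.
\end{cases}
\end{equation}
Here $n$ is the outward normal and $\nu>0$ is the squared frequency divided by the acceleration of gravity. A \emph{trapped mode} is a nonzero solution with
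\begin{equation}
\label{Eenergy}
\int_W|\nabla u|^2+\int_F u^2<\infty.
\end{equation}
Outgoing solutions of \eqref{Ewave} satisfy \eqref{Eenergy} (see \cite{KMV}), so uniqueness in the radiation and scattering problems is equivalent to the absence of trapped modes. McIver constructed trapped modes for a pair of surface-piercing bodies \cite{M96} and for submerged bodies \cite{M00}. To our knowledge, the basic case has remained open:

\begin{question}
\label{Qmain}
Can a single surface-piercing body in deep water support a trapped mode?
\end{question}

By a \emph{surface-piercing body} we mean a compact connected set $K\subset\overline\Hb$, with more than one point, such that $K\cap\R=[a,b]$ for some $a\leq b$ and $\Hb\setminus K$ is connected. No smoothness is required. Bulbs, fins, underwater shelves and curved thin barriers are all allowed. Our main result answers Question \ref{Qmain}.

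\begin{theorem}
\label{Tmain}
Let $K$ be a surface-piercing body, and let $W=\Hb\setminus K$ and $F=\R\setminus K$. Then \eqref{Ewave} has no trapped mode for any $\nu>0$.
\end{theorem}

Earlier results that hold at all frequencies restrict the shape of $K$. The best known extension of John's theorem is the following; for other sufficient conditions see \cite{KMV, K04}.

\begin{theorem}[Simon and Ursell, \cite{SU}]
\label{TSU}
A piecewise smooth surface-piercing body contained in $\{a-y\leq x\leq b+y\}$ supports no trapped mode in deep water.
\end{theorem}

Our proof has some resemblance to an argument of McGrath \cite[Lemma 2]{McGrath}, modeled on one of Choe and Soret \cite{CS}. To rule out a Steklov eigenfunction on a surface with a mirror symmetry, he pairs it with the coordinate function normal to the mirror. That coordinate has one sign on each half of the surface, so the pairing is positive, whereas Green's identity makes it zero. Here the free surface corresponds to the mirror, so the coordinate is the depth. A trapped mode need not have few nodal domains, and our proof uses a Rellich identity, which is quadratic in $u$. For a suitable multiplier, it says that the integral of the depth along the body, against a positive function built from $u^2$, is nonpositive.

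Rellich identities were brought into this subject by Vainberg and Maz'ya \cite{VM}, and conformal maps by Kreisel \cite{Kreisel}. The two have been combined before, for instance in \cite{K04}. What is new here is the choice of multipliers, for which the positivity of the depth replaces every hypothesis on the shape.

The method also applies to waves over an uneven bottom. A \emph{channel} is the region $W$ between $F=\R$ and a properly embedded curve in $\Hb$ which, outside a compact set, consists of a ray of $\{y=h_-\}$ going to the left and a ray of $\{y=h_+\}$ going to the right. Uniqueness in channels was known under restrictions on the bottom or on the frequency \cite{Kreisel, VM, FG, KMV}.

\begin{theorem}
\label{Tchannel}
Let $W$ be a channel and $\nu>0$. A solution of \eqref{Ewave} which is bounded for large $|x|$ and tends to zero at one end of $W$ vanishes identically.
\end{theorem}

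\begin{corollary}
\label{Cchannel}
In any channel and at any frequency, the scattering problem has at most one solution, and the transmission coefficient is not zero.
\end{corollary}

Finally, a \emph{container} is a bounded Lipschitz domain $W\subset\Hb$ whose boundary consists of $F=(a,b)$ and a Jordan arc meeting $\R$ only at its endpoints $a$ and $b$. In a container, \eqref{Ewave} is the \emph{sloshing problem}. It has eigenvalues $0=\nu_0<\nu_1\leq\nu_2\leq\cdots$ and eigenfunctions $u_0,u_1,u_2,\dots$.

\begin{conjecture}[see \cite{KKM, GP, LPPS}]
\label{Csimple}
All sloshing eigenvalues of a container are simple.
\end{conjecture}

Kozlov, Kuznetsov and Motygin \cite{KKM} proved that $\nu_1$ is simple when $W$ lies vertically below $F$. Levitin, Parnovski, Polterovich and Sher \cite{LPPS} proved, under assumptions on the corners at $a$ and $b$, that all large eigenvalues are simple. We prove the full conjecture.

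\begin{theorem}
\label{Tslosh}
In any container, every $\nu_n$ is simple, $u_n$ is continuous on $[a,b]$, and $(-1)^nu_n(a)u_n(b)>0$.
\end{theorem}

As was done for the fractional Laplacian on an interval in \cite{FGMP}, we deduce simplicity from an identity which prevents a boundary value from vanishing. We do not treat a surface-piercing body in water of finite depth, nor any three-dimensional problem.

Section \ref{Ssteklov} transfers \eqref{Ewave} to the half plane and establishes the identity. Section \ref{Sproof} contains the proof of Theorem \ref{Tmain}, and Section \ref{Sgeneral} treats channels and containers.

\section{Water Waves and a Steklov Problem on the Half Plane}
\label{Ssteklov}

We use a notion of solution which needs no regularity of the rigid boundary. On Lipschitz domains it includes the usual weak solutions, since these are smooth up to the flat boundary $F$. By taking real and imaginary parts, we may assume solutions are real.

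\begin{definition}
\label{Dsol}
A function $u\in C^\infty(W\cup F)$ is a \emph{solution} of \eqref{Ewave} if the integrals in \eqref{Eenergy} are finite over bounded subsets of $W$ and $F$, and
\begin{equation}
\label{Eweak}
\int_W\nabla u\cdot\nabla\varphi=\nu\int_Fu\varphi
\end{equation}
for every $\varphi\in C^\infty(W\cup F)$ which satisfies \eqref{Eenergy} and vanishes for large $|z|$.
\end{definition}

Let $\zeta=\xi+i\eta$ be the coordinate on a second copy of $\Hb$. We work with two models, each consisting of a set $I\subset\R$, a multiplier $X$, and a finite set $P$:
\begin{align*}
&\text{(M1)} & I&=\R\setminus[-1,1], & X(\zeta)&=\frac{(\zeta^2-1)^2}{\zeta}, & P&=\{-1,0,1\};\\
&\text{(M2)} & I&=(-1,1), & X(\zeta)&=(1+\zeta)^2, & P&=\{-1,1\}.
\end{align*}

\begin{definition}
\label{Dadm}
A holomorphic map $f:\Hb\to\Hb$ is \emph{admissible} if it extends continuously to $I$ with real values and, in the case (M2), $\im f$ is bounded. Such a map extends holomorphically across $I$ by reflection. Its \emph{weight} is the function $\rho$ equal to $f'$ on $I$ and to $0$ on $\R\setminus I$.
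\end{definition}

The positivity of the depth $\im f$ enters through the next lemma.

\begin{lemma}
\label{Lsign}
If $f$ is admissible, then $\rho>0$ and $(X\rho)'>0$ on $I$.
\end{lemma}
\begin{proof}
By the Herglotz theorem (see \cite{Donoghue}), a holomorphic map $f:\Hb\to\Hb$ has the form
\[
f(\zeta)=c+\beta\zeta+\int_\R\Big(\frac1{t-\zeta}-\frac{t}{1+t^2}\Big)d\mu(t).
\]
Here $c\in\R$, $\beta\geq0$, and $\mu$ is the vague limit of the measures $\pi^{-1}\im f(t+i\epsilon)\,dt$ as $\epsilon\searrow0$. Moreover $\int(1+t^2)^{-1}d\mu<\infty$, and $\beta$ and $\mu$ are not both zero. Since $f$ is real on $I$, we have $\mu(I)=0$. Hence, for $\xi\in I$,
\begin{equation}
\label{Erho}
\rho(\xi)=\beta+\int_{\R\setminus I}\frac{d\mu(t)}{(t-\xi)^2}>0,
\qquad
(X\rho)'(\xi)=\beta X'(\xi)+\int_{\R\setminus I}k_t'(\xi)\,d\mu(t),
\end{equation}
where $k_t(\xi)=X(\xi)/(t-\xi)^2$.

Consider (M1). For $\xi>1$ and $|t|\leq1$ we have $k_t(\xi)>0$ and
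\[
\frac{k_t'(\xi)}{k_t(\xi)}=\frac2{\xi-1}+\frac2{\xi+1}-\frac1\xi-\frac2{\xi-t}
\geq\frac2{\xi+1}-\frac1\xi=\frac{\xi-1}{\xi(\xi+1)}>0.
\]
Dropping the term $-2/(\xi-t)$ shows that $X'(\xi)>0$ as well. Since $X$ is odd and $k_t(\xi)=-k_{-t}(-\xi)$, both derivatives are also positive for $\xi<-1$. The claim follows from \eqref{Erho}.

Consider (M2). Since $\im f$ is bounded, $\beta=0$ and $\mu$ has no atoms. For $|\xi|<1<|t|$,
\[
k_t'(\xi)=\frac{2(1+\xi)(1+t)}{(t-\xi)^3}>0,
\]
and the claim again follows from \eqref{Erho}.
\end{proof}

Given an admissible $f$ and $\nu>0$, we consider real functions $U$, smooth on $\overline\Hb\setminus\{\pm1\}$, such that
\begin{equation}
\label{Ehalf}
\Delta U=0\quad\text{in }\Hb,\qquad -U_\eta=\nu\rho U\quad\text{on }\R\setminus\{\pm1\}.
\end{equation}
The function $\Omega=U_\xi-iU_\eta$ is holomorphic in $\Hb$. For $p\in\R$, let $C(p,r)$ be the semicircle $\overline\Hb\cap\{|\zeta-p|=r\}$, oriented counterclockwise, and define
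\begin{align*}
T(p,r)&=\im\int_{C(p,r)}X\Omega^2\,d\zeta+\nu\,(X\rho U^2)(p+r)-\nu\,(X\rho U^2)(p-r),\\
e(p,r)&=\int_{C(p,r)}|\nabla U|^2\,ds+\nu\,(\rho U^2)(p+r)+\nu\,(\rho U^2)(p-r).
\end{align*}
Then
\begin{equation}
\label{ETe}
|T(p,r)|\leq e(p,r)\max_{C(p,r)}|X|.
\end{equation}
Note that $\int_0^re(p,s)\,ds$ is the energy $\int|\nabla U|^2+\nu\int\rho U^2$ of $U$ in the half disk of radius $r$ about $p$.

\begin{lemma}
\label{Lrellich}
Let $U$ satisfy \eqref{Ehalf}. Suppose that
\[
\liminf_{R\to\infty}T(0,R)\leq0\qquad\text{and}\qquad\limsup_{r\to0}T(p,r)\geq0\quad\text{for each }p\in P.
\]
Then $U\equiv0$.
\end{lemma}
\begin{proof}
Take $R>2$ and radii $r_p<1/2$ for $p\in P$. Remove from the half disk $\overline\Hb\cap\{|\zeta|\leq R\}$ the disks $\{|\zeta-p|<r_p\}$, and let $J$ be the part of $I$ in the remaining region. On the real axis $X$ is real, and \eqref{Ehalf} gives
\[
\im\Omega^2=-2U_\xi U_\eta=\nu\rho\,(U^2)'.
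\]
The imaginary part of Cauchy's theorem for $X\Omega^2$ on this region therefore reads
\[
\nu\int_JX\rho\,(U^2)'\,d\xi+\im\int_{C(0,R)}X\Omega^2\,d\zeta-\sum_{p\in P}\im\int_{C(p,r_p)}X\Omega^2\,d\zeta=0.
\]
Integrating the first term by parts, we obtain
\begin{equation}
\label{Erellich}
\nu\int_J(X\rho)'\,U^2\,d\xi=T(0,R)-\sum_{p\in P}T(p,r_p).
\end{equation}
Let $R\to\infty$ and $r_p\to0$ along sequences realizing the limits in the hypothesis. By Lemma \ref{Lsign} and monotone convergence, $U=0$ on $I$. Then $U_\eta=0$ on $I$ by \eqref{Ehalf}, so $\Omega$ vanishes on $I$ and hence on $\Hb$. Thus $U\equiv0$.
\end{proof}

We now relate \eqref{Ewave} to \eqref{Ehalf}. Let $N$ be the complement of the closure of $I$ in $\R\cup\{\infty\}$. Thus $N=(-1,1)$ in (M1), while $\infty\in N$ in (M2).

\begin{lemma}
\label{Ltransfer}
Suppose that $f$ is admissible, maps $\Hb\cup I$ homeomorphically onto $W\cup F$, and is bounded near each point of $N$. If $u$ solves \eqref{Ewave}, then $U=u\circ f$ satisfies \eqref{Ehalf}. In the case (M2), $T(0,R)\to0$ as $R\to\infty$.
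\end{lemma}
\begin{proof}
The equation in $\Hb$ and the boundary condition on $I$ follow from the chain rule. Let $D$ be a small disk in the Riemann sphere about a point of $N$. By conformal invariance of the Dirichlet integral, $\nabla U\in L^2(D\cap\Hb)$. For $\psi\in C_c^\infty(D)$, we may take $\varphi=\psi\circ f^{-1}$ in \eqref{Eweak}, which gives $\int_{D\cap\Hb}\nabla U\cdot\nabla\psi=0$. The even extension of $U$ is therefore harmonic in $D$. So $U$ is smooth up to $N$ and $U_\eta=0$ there.

In (M2) this extension is harmonic at $\infty$. Hence $\Omega=O(|\zeta|^{-2})$ and $T(0,R)=O(R^{-1})$.
\end{proof}

\section{Proof of Theorem \ref{Tmain}}
\label{Sproof}

The multiplier in (M1) grows like $\zeta^3$, so we need the leading term of a trapped mode at infinity. It is well known that this term is a vertical dipole (cf.\ \cite{KMV}). Since the sign of the contribution from infinity depends on this fact, we include a proof.

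\begin{lemma}
\label{Lfar}
Let $W$ and $F$ be as in Theorem \ref{Tmain}, and let $u$ satisfy \eqref{Ewave} and \eqref{Eenergy}. Then there is a real number $A$ such that
\[
u_x-iu_y=\frac{iA}{z^2}+O(|z|^{-3})\qquad\text{as }z\to\infty\text{ in }\overline\Hb.
\]
In particular, $u=O(x^{-2})$ on $F$.
\end{lemma}
\begin{proof}
Put $\Phi=u_x-iu_y$. We first note that $\Phi$ and $\Phi'$ tend to zero as $z\to\infty$ in $\overline\Hb$. For $y\geq1$, this follows from \eqref{Eenergy} and Cauchy's estimates. For $y\leq1$, observe that by \eqref{Eenergy} and the Poincar\'e inequality, the $H^1$ norm of $u$ on the half disk of radius $2$ about $x\in F$ tends to zero as $|x|\to\infty$. The boundary estimates for the condition $u_y+\nu u=0$ then give the claim.

Differentiating this boundary condition in $x$ gives $\im\Phi'=\nu\re\Phi$ on $F$. Therefore
\[
G=\Phi'-i\nu\Phi
\]
is real on $F$, and it extends by reflection to the exterior of a large disk. Since it tends to zero at infinity, $G=\sum_{j\geq1}g_jz^{-j}$ with every $g_j$ real.

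Suppose that $G=O(|z|^{-m})$ for some $m\geq1$. The function $\Psi=\Phi-i\nu^{-1}G-\nu^{-2}G'$ tends to zero at infinity and satisfies
\[
(e^{-i\nu z}\Psi)'=-\nu^{-2}e^{-i\nu z}G''.
\]
Integrate along the horizontal ray $\{z\pm t:t\geq0\}$, with the sign chosen so that $\pm x\geq0$. On this ray $|e^{-i\nu z}|$ is constant and $|z\pm t|^2\geq|z|^2+t^2$. Hence
\[
|\Psi(z)|\leq\nu^{-2}\int_0^\infty|G''(z\pm t)|\,dt=O(|z|^{-m-1}),
\]
and so $\Phi=i\nu^{-1}g_mz^{-m}+O(|z|^{-m-1})$.

Taking $m=1$ and using $\Phi\in L^2(W)$, we find $g_1=0$. Taking $m=2$ then gives the expansion, with $A=g_2/\nu$. The last assertion holds because $\nu u=\im\Phi$ on $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Let $K^*$ be the union of $K$ and its reflection through $\R$. This set is a continuum with more than one point, and its complement in the Riemann sphere $\hat\C$ is connected. By the Riemann mapping theorem, there is a unique conformal map
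\[
f:\hat\C\setminus[-1,1]\to\hat\C\setminus K^*
\qquad\text{with}\qquad
f(\zeta)=\beta\zeta+O(1)\text{ at }\infty\text{ for some }\beta>0.
\]
Uniqueness implies $f(\bar\zeta)=\overline{f(\zeta)}$. Since $f$ is injective, $f(\zeta)$ is real exactly when $\zeta$ is. It follows that $f$ maps $\Hb$ onto $W$ and $\R\setminus[-1,1]$ onto $F$. It also maps bounded sets to bounded sets. Thus $f$ is admissible for (M1) and satisfies the hypotheses of Lemma \ref{Ltransfer}.

Let $u$ satisfy \eqref{Ewave} and \eqref{Eenergy}, and put $U=u\circ f$. We check the hypotheses of Lemma \ref{Lrellich} at $\pm1$, at $0$, and at $\infty$.

By \eqref{Eenergy}, the functions $e(\pm1,r)$ are integrable near $r=0$, so $\liminf_{r\to0}r^2e(\pm1,r)=0$. Since $X$ has double zeros at $\pm1$, \eqref{ETe} gives
\[
\liminf_{r\to0}|T(\pm1,r)|=0.
\]

Near $0$ we have $\rho=0$ and $X=\zeta^{-1}+O(|\zeta|)$. Moreover $\Omega$ is smooth there, and $\Omega(0)=U_\xi(0)$ is real. Hence
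\[
\lim_{r\to0}T(0,r)=\pi U_\xi(0)^2\geq0.
\]

Finally, Lemma \ref{Lfar} gives $\Omega=i(A/\beta)\zeta^{-2}+O(|\zeta|^{-3})$ at infinity, so that
\[
X\Omega^2=-\frac{A^2}{\beta^2\zeta}+O(|\zeta|^{-2}).
\]
It also gives $X\rho U^2=O(|\xi|^{-1})$ on the real axis. Since $A$ is real,
\[
\lim_{R\to\infty}T(0,R)=-\pi A^2/\beta^2\leq0.
\]
Lemma \ref{Lrellich} now shows that $u\equiv0$.
\end{proof}

\section{Domains $W$ with General Bottoms}
\label{Sgeneral}

Throughout this section we use the model (M2). Its multiplier has a double zero at $-1$ but does not vanish at $1$. Thus almost nothing is required of a solution at the left end of $F$, while some decay is required at the right end.

We begin with channels. In an end of constant depth $h$, separation of variables shows that a bounded solution has the form
\begin{equation}
\label{Emodes}
u=(c\,e^{ikx}+c'e^{-ikx})\cosh k(h-y)+\sum_{j\geq1}c_je^{-\kappa_j|x|}\cos\kappa_j(h-y).
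\end{equation}
Here $k>0$ solves $k\tanh kh=\nu$, and $\kappa_1<\kappa_2<\cdots$ are the positive roots of $\kappa\tan\kappa h=-\nu$. The series and its gradient are $O(e^{-\kappa_1|x|})$. Because $\tan\kappa_1h<0$, at every frequency we have
\begin{equation}
\label{Egap}
\gamma:=\frac{\kappa_1h}{\pi}>\frac12.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Tchannel}]
After reflecting in a vertical line if necessary, we may assume that $u\to0$ as $x\to+\infty$. For small $\epsilon>0$, the map $z\mapsto e^{\epsilon z}$ takes $W$ conformally onto a Jordan domain in $\hat\C$. By Carath\'eodory's theorem \cite{Pom}, there is then a conformal map $f:\Hb\to W$ which extends to a homeomorphism of the boundaries, takes $(-1,1)$ onto $F$, and takes $\pm1$ to the ends $x=\pm\infty$. This map is admissible, and Lemma \ref{Ltransfer} applies to $U=u\circ f$.

The function $E=-\exp(-\pi f/h_+)$ maps a small half disk about $1$ injectively into $\Hb$, is real on the diameter, and vanishes at $1$. By reflection it extends conformally to a disk, so $E'(1)\neq0$. Hence $e^{-\pi\re f/h_+}=O(|\zeta-1|)$ and $f'=O(|\zeta-1|^{-1})$ near $1$. In the same way, using $\exp(\pi f/h_-)$, we get $f'=O(|\zeta+1|^{-1})$ near $-1$.

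In the left end, $u$ and $\nabla u$ are bounded by \eqref{Emodes}. So $e(-1,r)=O(r^{-1})$, and $T(-1,r)=O(r)$ by \eqref{ETe}.

In the right end $c=c'=0$, so $|u|+|\nabla u|=O(e^{-\kappa_1x})$. This gives $U=O(|\zeta-1|^\gamma)$ and $\nabla U=O(|\zeta-1|^{\gamma-1})$. Thus $T(1,r)=O(r^{2\gamma-1})$, which tends to zero by \eqref{Egap}. By Lemma \ref{Lrellich}, $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cchannel}]
Let $u$ be the difference of two complex solutions with the same incident wave. Its oscillating part in each end is $\tau_\pm e^{ik_\pm|x|}\cosh k_\pm(h_\pm-y)$ for some $\tau_\pm\in\C$. Testing \eqref{Eweak} with $\chi(x)\bar u$, where $\chi$ is a cutoff function, shows that the flux $\im\int\bar uu_x\,dy$ has the same value in both ends. By \eqref{Emodes}, this value is both a positive multiple of $|\tau_+|^2$ and a negative multiple of $|\tau_-|^2$. So $\tau_\pm=0$, and $u\equiv0$ by Theorem \ref{Tchannel}.

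A scattering solution with transmission coefficient zero would tend to zero at one end. By Theorem \ref{Tchannel} it would vanish identically, which is impossible since it contains the incident wave.
\end{proof}

For containers, it is convenient to allow maps $f$ which are not injective. Let $\Pcal$ be the set of admissible maps whose weight satisfies
\begin{equation}
\label{Eholder}
\rho(\xi)\leq C(1-|\xi|)^{\alpha-1}\quad\text{on }I
\end{equation}
for some $C>0$ and $\alpha\in(0,1)$. This set is convex.

Let $\Dcal$ be the space of functions on $\Hb$ with finite Dirichlet integral, with squared norm $\int_\Hb|\nabla U|^2+\int_IU^2$. The trace map $\Dcal\to L^q(I)$ is compact for all $q<\infty$, and \eqref{Eholder} puts $\rho$ in $L^p(I)$ for some $p>1$. Hence for $f\in\Pcal$ the problem
\begin{equation}
\label{Eeig}
\int_\Hb\nabla U\cdot\nabla\psi=\nu\int_I\rho U\psi\qquad\text{for all }\psi\in\Dcal
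\end{equation}
has a discrete spectrum $0=\nu_0<\nu_1\leq\cdots$, given by the min-max principle. By elliptic regularity, its eigenfunctions satisfy \eqref{Ehalf}.

\begin{lemma}
\label{Lend}
Let $f\in\Pcal$, and let $U\in\Dcal$ be a nonzero solution of \eqref{Eeig} with $\nu>0$. Then $U$ is H\"older continuous on $\overline\Hb$, and $U(1)$ and $U(-1)$ are both nonzero. Consequently, every eigenvalue of \eqref{Eeig} is simple.
\end{lemma}
\begin{proof}
Put $g=\rho U$. Then $g\in L^p(I)$ for some $p\in(1,\infty)$, and $\int_Ig=0$ by \eqref{Eeig} with $\psi=1$. We claim that
\begin{equation}
\label{Elog}
U(\zeta)=\text{const}-\frac\nu\pi\int_I\log|\zeta-s|\,g(s)\,ds.
\end{equation}
Indeed, the even extension of $U$ and the logarithmic potential in \eqref{Elog} have the same distributional Laplacian on $\C$. Their difference is an entire harmonic function whose gradient is square integrable near infinity, so it is constant.

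Writing $d=|\zeta-\zeta'|$, we deduce from \eqref{Elog} that
\begin{equation}
\label{Ediff}
|U(\zeta)-U(\zeta')|\leq\frac\nu\pi\int_I\Big[\log\Big(1+\frac d{|s-\re\zeta|}\Big)+\log\Big(1+\frac d{|s-\re\zeta'|}\Big)\Big]|g(s)|\,ds.
\end{equation}
By H\"older's inequality and scaling, this yields
\begin{equation}
\label{Emod}
|U(\zeta)-U(\zeta')|\leq C_p\,\nu\,\|g\|_{L^p}\,d^{1-1/p}.
\end{equation}

Suppose now that $U(1)=0$. Assume that $|U|\leq C|\zeta-1|^\theta$ on $I$ for some $\theta\geq0$, as is the case for $\theta=0$. By \eqref{Eholder}, $|g(s)|\leq C|s-1|^{\delta-1}$ whenever $0<\delta<1$ and $\delta\leq\theta+\alpha$. Take $\zeta'=1$ in \eqref{Ediff} and substitute $s=1+\sigma d$. The resulting integral in $\sigma$ is bounded independently of $\zeta$, because $0<\delta<1$ and $|\re\zeta-1|\leq d$. Hence $|U(\zeta)|\leq C|\zeta-1|^\delta$ on $\overline\Hb$. After finitely many such steps,
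\[
|U(\zeta)|\leq C|\zeta-1|^{3/4}.
\]

Let $\chi$ be a cutoff function which equals $1$ for $|\zeta-1|\leq r$, vanishes for $|\zeta-1|\geq2r$, and satisfies $|\nabla\chi|\leq2/r$. Taking $\psi=\chi^2U$ in \eqref{Eeig} gives
\[
\int_\Hb|\nabla(\chi U)|^2=\int_\Hb|\nabla\chi|^2U^2+\nu\int_I\rho\chi^2U^2.
\]
Both terms on the right are $O(r^{3/2})$. Thus $\int_0^re(1,s)\,ds=O(r^{3/2})$, and \eqref{ETe} gives $\liminf_{r\to0}|T(1,r)|=0$.

At $-1$, the multiplier has a double zero and $e(-1,r)$ is integrable, so $\liminf_{r\to0}|T(-1,r)|=0$. At infinity, \eqref{Elog} and $\int_Ig=0$ give $\Omega=O(|\zeta|^{-2})$, so $T(0,R)\to0$. Lemma \ref{Lrellich} now forces $U\equiv0$, a contradiction. Hence $U(1)\neq0$.

The map $\zeta\mapsto-\overline{f(-\bar\zeta)}$ lies in $\Pcal$ and has weight $\rho(-\xi)$, so also $U(-1)\neq0$. Finally, $U\mapsto U(1)$ is an injective linear functional on each eigenspace, so the eigenspaces are one-dimensional.
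\end{proof}

\begin{proof}[Proof of Theorem \ref{Tslosh}]
Let $f:\Hb\to W$ be a conformal map whose boundary extension takes $(-1,1)$ onto $F$. A conformal map from a disk onto a bounded Lipschitz domain is H\"older continuous up to the boundary \cite[Chapter 5]{Pom}. Applying Cauchy's estimate to the reflected map on the disk of radius $1-|\xi|$ about $\xi\in I$, we obtain \eqref{Eholder}. So $f\in\Pcal$. Composition with $f$ identifies $H^1(W)$ with $\Dcal$, and the sloshing problem with \eqref{Eeig}. Simplicity and continuity thus follow from Lemma \ref{Lend}.

To determine the sign, let $f_0\in\Pcal$ be the corresponding map for the rectangle $(0,\pi)\times(0,1)$. Its eigenfunctions are $\cos nx\cosh n(1-y)$, with eigenvalues $n\tanh n$, so the assertion holds for the rectangle. For $t\in[0,1]$, put $f_t=(1-t)f_0+tf\in\Pcal$, and let $\rho_t$ be its weight. Fix $n\geq1$, and let $U_t$ be an $n$th eigenfunction for $f_t$ with $\int_I\rho_tU_t^2=1$. By Lemma \ref{Lend}, $U_t$ is unique up to sign, and
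\[
m(t)=U_t(-1)\,U_t(1)
\]
is well defined and nonzero. It suffices to show that $m$ is continuous.

The weights satisfy \eqref{Eholder} uniformly in $t$, and they vary continuously in $L^p(I)$ for some $p>1$. By the min-max principle, $\nu_n$ is continuous in $t$. Since $\int_\Hb|\nabla U_t|^2=\nu_n$ and $\int_I\rho_tU_t=0$, the functions $U_t$ are bounded in $\Dcal$. By \eqref{Emod} they are equicontinuous on $[-1,1]$. So if $t_j\to t$, a subsequence of $U_{t_j}$ converges, weakly in $\Dcal$ and uniformly on $[-1,1]$, to a normalized $n$th eigenfunction for $f_t$. This limit is $\pm U_t$, and hence $m$ is continuous.
\end{proof}

Combining Theorem \ref{Tslosh} with a nodal domain argument determines the shape of the fundamental mode.

\begin{corollary}
\label{Cnodal}
In any container, $u_1$ changes sign exactly once on $F$. If the container is invariant under reflection through a vertical line, then $u_n$ is even under this reflection for even $n$, and odd for odd $n$.
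\end{corollary}
\begin{proof}
By Courant's argument (cf.\ \cite[Lemma 1]{McGrath}), $u_1$ has exactly two nodal domains. Indeed, if it had three, a nonzero combination of its restrictions to two of them would have mean zero on $F$ and Rayleigh quotient $\nu_1$. That combination would be harmonic and would vanish on the third, which is impossible.

Suppose $u_1$ had alternating signs at points $x_1<x_2<x_3<x_4$ of $F$. We could then join $x_1$ to $x_3$ through one nodal domain, and $x_2$ to $x_4$ through the other. These disjoint paths in $\Hb$ would have to cross. So $u_1$ changes sign at most twice on $F$, and since $u_1(a)u_1(b)<0$, it does so exactly once.

In a symmetric container, simplicity forces each $u_n$ to be even or odd. The reflection exchanges $a$ and $b$, so the parity is the sign of $u_n(a)u_n(b)$, which is $(-1)^n$.
\end{proof}

\end{document}
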